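# Blow-up for long-wave unstable thin-film equations with general mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertozzi and Pugh conjectured that nonnegative solutions of $h_t=-(f(h)h_{xxx})_x-(g(h)h_x)_x$ can blow up when $g(s)/(s^2f(s))\to\infty$. We prove this on the circle and on the line, under one regularity condition at infinity that is automatic for coefficients built from powers, exponentials and logarithms. Every energy-dissipating weak solution of sufficiently negative energy is unbounded, and it blows up in finite time if $f$ is bounded below at infinity. For the critical equation $f=s^n$, $g=s^{n+2}$, we prove that $2\pi\sqrt{2/3}$ is the exact mass threshold for unboundedness for all $n>0$, and for finite-time blow-up when $0<n\le17/4$. This includes the no-slip exponent $n=3$. The proofs use the first integral of compactly supported steady states in place of a virial identity.

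## 1. Introduction

We study nonnegative solutions of

$$h_t=-(f(h)h_{xxx})_x-(g(h)h_x)_x \tag{1}$$

on $X=\mathbb R/L\mathbb Z$ or $X=\mathbb R$. On the line we put $L=\infty$. Throughout we assume:

* $f\in C([0,\infty))$ is smooth and positive on $(0,\infty)$, and $f(0)=0$;
* $k=g/f\ge0$ is smooth on $(0,\infty)$ and extends continuously to $0$.

Define $F$ by $F''=k$ and $F(0)=F'(0)=0$. Set

$$M=\int h,\qquad E(h)=\int\Big(\tfrac12h_x^2-F(h)\Big),\qquad K(s)=\frac{g(s)}{s^2f(s)}.$$

Bertozzi and Pugh [3] studied the periodic problem and conjectured that the behaviour of $K$ at infinity decides whether blow-up is possible. They proved boundedness when $K\to0$ and predicted blow-up when $K\to\infty$. For power laws $f=s^n$, $g=s^m$, the critical line is $m=n+2$.

### Previous results

* For $n=1$ and $m\ge3$, Bertozzi and Pugh [4] constructed a blowing-up weak solution on $\mathbb R$ from compactly supported data of negative energy. They used a second-moment identity, due to Bernoff, that is special to $n=1$.
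* Chugunova, Pugh and Taranets [6] state an extension, on $\mathbb R$, to three ranges: $0<n\le\frac12$ with $4-n\le m<6-n$; $\frac12<n\le1$ with $m\ge4-n$; and $1<n<2$ with $m\ge n+2$. See also [7].
* For $m=n+2$, Witelski, Bernoff and Bertozzi [14] identified the critical mass $M_c=2\pi\sqrt{2/3}$. Slepčev and Pugh [11] found compactly supported, zero-contact-angle, self-similar blow-up solutions for $0<n<3/2$, and showed that there are none for $n\ge3/2$.
* For $n=1$ and $m>3$, Bian [5] obtained the sharp dichotomy on $\mathbb R$ below the ground-state energy.
* On the circle, numerical evidence of blow-up is given in [3, 9].
* The abstract of [1] announces the blow-up part of the conjecture "in the power law case". I have seen only that abstract, which mentions neither general coefficients nor sharp thresholds. I therefore do not claim as new the bare existence of a blowing-up solution for power laws.

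### Results

We work with *energy solutions*, that is, weak solutions satisfying the energy inequality (see §2). They exist for all nonnegative data in $H^1\cap L^1$. They need not be unique, and our theorems apply to all of them. A solution on $[0,T^*)$ *blows up at $T^*$* if $T^*<\infty$ and $\|h(t)\|_\infty\to\infty$ as $t\uparrow T^*$.

The supercritical hypothesis is

$$K(s)>0\ \text{ for large }s,\qquad \frac{s^2K'(s)}{K(s)}\to+\infty\quad(s\to\infty). \tag{S}$$

**Theorem 1 (general coefficients).** Assume (S), and fix $X$ and $\bar M>0$. There are $e_1,C>0$ such that every maximal energy solution with $M\le\bar M$ and $E(h_0)\le-e_1$ has the following properties.

(a) It is unbounded.

(b) If $\liminf_{s\to\infty}f(s)>0$, it blows up at a time $T^*\le C|E(h_0)|^{-1/2}$.

If $K\to\infty$, smooth data of this kind exist with any mass in $(0,\bar M]$. On the circle they can be chosen positive.

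Suppose that $K\to\infty$ and that $s^2K'/K$ has a limit in $[-\infty,\infty]$. The limit must be $+\infty$, since otherwise $\log K$ would be bounded above. Such a limit exists whenever $K$ is, for large $s$, one of Hardy's logarithmico-exponential functions. **So Theorem 1 proves the conjecture for all such coefficients, however slowly $K$ diverges.** Examples are all power laws with $n>0$ and $m>n+2$, and $f=s^3+s^2$ with $g=s^2f(s)\log\log(3+s)$.

**Theorem 2 (critical case).** Let $g=s^2f$. Consider a maximal energy solution with

$$E(h_0)<-10^5M^4/L^3. \tag{2}$$

On the line this means $E(h_0)<0$.

(a) The solution is unbounded.

(b) If $f(s)\ge c_0\min(s^{17/4},1)$ for some $c_0>0$, it blows up at a time
$$T^*\le C(M,c_0)\big(|E(h_0)|^{-4/3}+|E(h_0)|^{-11/4}\big).$$
This applies to $f=s^n$ for every $0<n\le17/4$.

(c) For every $M>M_c$ there are smooth data of mass $M$ satisfying (2), positive if $X$ is a circle. If $M<M_c$, every maximal energy solution of mass $M$ is global and bounded.

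Boundedness below $M_c$ is the known half of the threshold [14].

For the last theorem let $X=\mathbb R$ and $g=s^{r-2}f$ with $r>4$. Put $U(h)=\int F(h)$. Let $C_r$ be the best constant in Sz.-Nagy's inequality [12],

$$U(h)\le C_rM^{(r+2)/3}\Big(\int h_x^2\Big)^{(r-1)/3}.$$

For fixed $M>0$ it gives $E\ge\psi(U)$, where

$$\psi(u)=\tfrac12\big(u/(C_rM^{(r+2)/3})\big)^{3/(r-1)}-u.$$

The function $\psi$ has a unique maximum point $U_*>0$, with value $E_*=(r-4)U_*/3$.

**Theorem 3 (sharp dichotomy).** In this setting, assume $\liminf_{s\to\infty}f(s)>0$ and $E(h_0)<E_*$. If $U(h_0)<U_*$, every maximal energy solution is global and bounded. If $U(h_0)>U_*$, every maximal energy solution blows up in finite time.

This extends the dichotomy of [5] from $f(s)=s$ to general mobilities, and it needs no moment assumption.

### The method

Where $h>0$, put

$$P=h_{xx}+F'(h),\qquad Q=hP-\tfrac12h_x^2-F(h).$$

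Equation (1) reads $h_t+(f(h)P_x)_x=0$, and

$$Q_x=hP_x. \tag{3}$$

The idea comes from the work of Germain, Harrop-Griffiths and Marzuola [8] on compactons for degenerate KdV and Schrödinger equations. Under their substitution $h=u^2$, their Hamiltonian becomes a multiple of $E$ for a power $F$, and their first integral $B$ becomes $-Q/4$. Compactons have $B\ge0$, while $B<0$ gives periodic waves. Integrating the first integral gives a Pohozaev identity for the energy.

We apply these facts to profiles that are not stationary. Negative energy forces $Q$ to be large and positive somewhere. If $Q$ stayed nearly constant, the profile would follow a periodic wave and use more mass than it has. So $Q$ must vary, and by (3) this costs dissipation.

The result is a superlinear lower bound for the dissipation in terms of $-E$. Deducing blow-up from such a bound is the scheme Winkler [13] used for the Keller–Segel system. Theorem 3 also uses the potential-well argument of Payne and Sattinger [10].

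## 2. Energy solutions

A function $0\le h\in H^1(X)\cap L^1(X)$ is *admissible* if $h\in H^3_{\rm loc}(\{h>0\})$ and

$$D(h):=\int_{\{h>0\}}f(h)P_x^2<\infty.$$

On $\{h>0\}$ we then have $h\in C^2$ and $P,Q\in H^1_{\rm loc}$, and (3) holds. No contact-angle condition is imposed.

An *energy solution* on $[0,T)$ with datum $h_0=h(0)$ is a continuous function $h\ge0$ on $X\times[0,T)$ such that:

1. $h(t)$ is bounded in $H^1\cap L^1$ on compact subintervals of $[0,T)$, and is admissible for a.e. $t$;
2. $h_t+J_x=0$ in distributions, where $J=\mathbf 1_{\{h>0\}}f(h)P_x$;
3. for all $t<T$,
$$E(h(t))+\int_0^tD(h(\tau))\,d\tau\le E(h_0). \tag{4}$$

It is *maximal* if it has no extension to a longer interval. The following facts are of a standard kind. We prove them in §5.

**Proposition 4.** Every $0\le h_0\in H^1\cap L^1$ is the datum of a maximal energy solution. Every energy solution conserves mass, and $t\mapsto\int F(h(t))$ is continuous. A maximal energy solution with finite lifespan $T^*$ blows up at $T^*$.

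**Lemma 5.** Let $h$ be an energy solution on $[0,T)$. Put $e(t)=\bar E-E(h(t))$, where $\bar E$ is a constant with $e(0)>0$. Suppose $D(h(t))\ge\Phi(e(t))$ for a.e. $t$, with $\Phi$ positive, continuous and nondecreasing on $[e(0),\infty)$. Then
$$T\le\int_{e(0)}^\infty \frac{ds}{\Phi(s)}.$$

*Proof.* Let $Y(t)=e(0)+\int_0^tD$. By (4), $Y\le e$. Hence $Y'\ge\Phi(Y)$ a.e. Divide by $\Phi(Y)$ and integrate. ∎

## 3. The supercritical case

For $\delta>0$ define

$$V_\delta(h)=-3E(h)+\int\big[(h-\delta)F'(h)-4F(h)\big].$$

**Lemma 6 (truncated Pohozaev inequality).** Let $h$ be admissible with mass at most $M$, and let $\delta>M/L$. Suppose $f\ge\mu>0$ on $[\delta,\|h\|_\infty]$. If $V_\delta(h)\ge e+\gamma\int h^3$ for some $e,\gamma>0$, then

$$D(h)\ge\mu\,\delta^2\gamma^{1/2}M^{-5/2}e^{3/2}.$$

*Proof.* The set $\Omega=\{h>\delta\}$ has measure at most $M/\delta<L$. Its components are therefore bounded intervals with $h=\delta$ at both ends. Put

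$$Q_\delta=(h-\delta)P-\tfrac12h_x^2-F(h)+F(\delta).$$

Then $(Q_\delta)_x=(h-\delta)P_x$. At the ends of each component, $Q_\delta=-\frac12h_x^2\le0$. Hence, everywhere in $\Omega$,

$$Q_\delta\le\int_\Omega h|P_x|\le\mu^{-1/2}\|h\|_2D^{1/2}.$$

Integrating $(h-\delta)h_{xx}$ by parts on each component gives

$$\int_\Omega Q_\delta=\int_\Omega\Big[-\tfrac32h_x^2+(h-\delta)F'(h)-F(h)\Big]+F(\delta)|\Omega|.$$

The bracket is nonpositive outside $\Omega$, and its integral over $X$ is $V_\delta$. Thus

$$V_\delta\le\int_\Omega Q_\delta\le\frac M\delta\,\mu^{-1/2}\|h\|_2D^{1/2}.$$

Finally, $\|h\|_2^4\le M\int h^3\le MV_\delta/\gamma$. Substituting gives $D\ge\mu\delta^2\gamma^{1/2}M^{-5/2}V_\delta^{3/2}$, and $V_\delta\ge e$. ∎

**Proof of Theorem 1.** Take $\delta=1+\bar M/L$ and $Z(s)=(s-2\delta)F'(s)-4F(s)$. Since $F''=s^2K$, hypothesis (S) gives

$$Z''(s)=sK(s)\Big[\Big(1-\frac{2\delta}s\Big)\frac{s^2K'(s)}{K(s)}-4\delta\Big]>0\quad\text{for large }s.$$

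Also $Z\in C^1([0,\infty))$ and $Z(0)=0$. Hence $Z(s)\ge-Cs$ for all $s\ge0$.

By (S), $K$ is eventually positive and increasing. So $\delta F'(s)\ge\gamma s^3-Cs$ for some $\gamma>0$. With $e=-E(h)$, we obtain

$$V_\delta(h)\ge3e+\gamma\int h^3-2C\bar M\ge e+\gamma\int h^3\qquad\text{whenever }e\ge e_1:=C\bar M.$$

By (4), the condition $e\ge e_1$ persists in time.

In case (b), $\inf_{[\delta,\infty)}f>0$, so Lemma 6 gives $D\ge ce^{3/2}$ for a.e. $t$. Lemma 5 with $\bar E=0$ and Proposition 4 prove (b).

For (a), suppose the solution is bounded by some $N>\delta$. The same argument with $\mu=\min_{[\delta,N]}f$ shows that it blows up, a contradiction.

To construct data of mass $M$, choose $0\le\varphi\in C_c^\infty(\mathbb R)$ with integral $M$ (line) or $M/2$ (circle). For large $\lambda$ put $h_0=\lambda\varphi(\lambda x)+M/(2L)$. If $K\to\infty$, then for each $R$ we have $F(s)\ge Rs^4-C_Rs$. Hence

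$$E(h_0)\le\lambda^3\int\big(\tfrac12\varphi_x^2-R\varphi^4\big)+C_RM.$$

Fix $R$ large and let $\lambda\to\infty$. Then $E(h_0)\to-\infty$. ∎

**Proof of Theorem 3.** Since $\psi(U(h(t)))\le E(h_0)<E_*$, the continuous function $U(h(t))$ never equals $U_*$.

If $U(h_0)<U_*$, then $\int h_x^2\le2(E_*+U_*)$ at all times. With mass conservation this bounds $h$, so the solution is global.

If $U(h_0)>U_*$, then $U>U_*$ at all times. Hence

$$\int F'(h)+\int h^3\le C(M+U)\le C_1U.$$

Put $e=E_*-E(h)\ge e(0)>0$, $\kappa=\min(e(0)/U_*,\,r-4)$ and $\delta=\kappa/(2C_1)$. Using $sF'=rF$ and $3E_*=(r-4)U_*$, we get

$$V_\delta=3e+(r-4)(U-U_*)-\delta\int F'(h)\ge e+\frac\kappa2U\ge e+\delta\int h^3.$$

Lemmas 6 and 5 and Proposition 4 finish the proof. ∎

## 4. The critical case

In this section $F(s)=s^4/12$. Now $sF'-4F=0$, so nothing absorbs the term $-\delta\int F'(h)$ in $V_\delta$. Indeed, there are steady compactons of zero energy, fixed mass and arbitrary height. We argue pointwise instead.

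Write $y=\frac12h_x^2+F(h)$. On $\{h>0\}$,

$$hP=Q+y,\qquad y_x=h_xP. \tag{5}$$

In particular, $P>0$ wherever $Q>0$.

**Lemma 7 (negative energy forces large $Q$).** Let $h$ be admissible with mass $M$, and suppose $E(h)<-\sigma M$ with $\sigma>0$. Then there are $H\in[\sigma^{1/3},\|h\|_\infty]$ and $x_0\in\{h>0\}$ such that

$$Q(x_0)\ge\frac{\sigma H}{24},\qquad \frac{P(x_0)}{Q(x_0)}\le\frac{4H^2}{\sigma}. \tag{6}$$

*Proof.* For $H\ge\sigma^{1/3}$ put $\delta=\sigma/(2H^2)$, so that $\delta\le\sigma^{1/3}/2\le H/2$. Let $as-b$ be the chord of $F$ between $\delta$ and $H$:

$$a=\frac{H^3+H^2\delta+H\delta^2+\delta^3}{12},\qquad b=\frac{\delta H(H^2+H\delta+\delta^2)}{12}.$$

Then $a\le H^3/6$ and $\sigma H/24\le b\le\sigma H/12$. Moreover,

$$S(s):=as-b-F(s)=\tfrac1{12}(s-\delta)(H-s)\big(s^2+(H+\delta)s+H^2+H\delta+\delta^2\big). \tag{7}$$

Suppose that for some $H\in[\sigma^{1/3},\|h\|_\infty]$ a point of $\{h>0\}$ satisfies both $y+b\le ah$ and $Q\ge b$. At that point $h\ge b/a$, so

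$$P=\frac{y+Q}h\le a+\frac{Q-b}h\le\frac abQ.$$

This gives (6). We may therefore assume that for every such $H$, everywhere in $\{h>0\}$,

$$y+b\le ah\ \Longrightarrow\ Q<b. \tag{8}$$

We shall deduce $E(h)\ge-\sigma M$, a contradiction.

*Step 1: the shape of a tall peak.* Call a critical point $x_1$ of $h$ *tall* if $H:=h(x_1)\ge\sigma^{1/3}$. Use the values $\delta,a,b$ belonging to this $H$. At $x_1$ we have $y+b=aH$. By (8) and (5), $P(x_1)<a<F'(H)$. Hence $h_{xx}(x_1)<0$.

Let $(x_1,x_2)$ be the maximal interval to the right of $x_1$ on which $h_x<0$ and $h>\delta$. It is bounded. The function $z=(y+b)/h$ satisfies

$$z(x_1)=a,\qquad z_x=\frac{(Q-b)h_x}{h^2}.$$

By (8), $z_x>0$ at every point of $(x_1,x_2)$ where $z\le a$. Thus $z\ge a$ on $[x_1,x_2]$, that is,

$$h_x^2\ge2S(h). \tag{9}$$

Since $S>0$ on $(\delta,H)$, maximality forces $h(x_2)=\delta$. The same argument applies to the left of $x_1$.

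Consequently, on the component $I$ of $\{h>\delta\}$ containing $x_1$, the function $h$ rises from $\delta$ to $H$ and falls back to $\delta$. It has no other critical point in $I$, and (9) holds on $I$.

*Step 2: the energy of a peak.* Let $E_I=\int_I(\frac12h_x^2-F(h))$ and $m_I=\int_Ih$. Change variables to $s=h(x)$ on each side of $x_1$. The function $v\mapsto v/2-F(s)/v$ is increasing for $v>0$, so (9) gives

$$E_I\ge2\int_\delta^H\frac{S-F}{\sqrt{2S}}\,ds.$$

Because $sF'=4F$,

$$\big(s\sqrt{2S}\big)'=\frac{3(S-F)+b}{\sqrt{2S}}.$$

The integral of the left side over $(\delta,H)$ is zero. By (7), $2S\ge H^2(s-\delta)(H-s)/6$ on this interval. Therefore

$$E_I\ge-\frac{2b}3\int_\delta^H\frac{ds}{\sqrt{2S}}\ge-\frac{2b}3\cdot\frac{\pi\sqrt6}{H}\ge-\sigma.$$

This gives $E_I\ge-\sigma m_I$ if $m_I\ge1$.

If $m_I<1$, use Cauchy–Schwarz:

$$m_I\int_Ih_x^2\ge\Big(\int_Ih^{1/2}|h_x|\Big)^2=\tfrac{16}9\big(H^{3/2}-\delta^{3/2}\big)^2\ge\tfrac12H^3.$$

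Then $E_I\ge H^3\big(\frac1{4m_I}-\frac{m_I}{12}\big)>0$. So $E_I\ge-\sigma m_I$ in both cases.

*Step 3: summation.* Any two components of superlevel sets of $h$ are nested or disjoint. Each interval $I$ contains only one critical point, so distinct tall points have disjoint intervals.

Each component of $\{h>\sigma^{1/3}\}$ contains a maximum point, which is tall, and lies in that point's interval. Outside all the intervals we thus have $h\le\sigma^{1/3}$, and so $F(h)\le\sigma h$. Summing gives $E(h)\ge-\sigma M$. ∎

**Lemma 8 (large $Q$ costs dissipation).** Let $h$ be admissible with mass $M$. Suppose $h(x_0)>0$ and $q:=Q(x_0)>36^3(M/L)^4$. Put $p=P(x_0)$. Then there is an interval $I\subset X$ such that

$$\frac q{6p}\le h\le(36p)^{1/3}\ \text{ on }I,\qquad\int_Ih^{-3/2}\le(10+3M)\frac{\sqrt p}q, \tag{10}$$

and

$$q^2\le4D(h)\int_I\frac{h^2}{f(h)}. \tag{11}$$

*Proof.* Let $I=[x_0,x_1)$ be the maximal interval of length at most $L$ on which $h>0$ and $\int_{x_0}^x|Q_x|<q/2$. On $I$ we have $Q\ge q/2$. By (3) and (5),

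$$\frac{|P_x|}P=\frac{|Q_x|}{hP}\le\frac{|Q_x|}Q\le\frac2q|Q_x|.$$

Hence $|\log(P/p)|\le1$, and $p/3\le P\le3p$ on $I$.

Each of the three terms of $hP=Q+\frac12h_x^2+\frac1{12}h^4$ is nonnegative on $I$. This gives the pointwise bounds in (10), and also $h_x^2\le6ph$. The lower bound on $h$ and the finiteness of the mass show that $x_1<\infty$ and $h(x_1)>0$.

Suppose $I$ were a full period. Then

$$\frac{pL}3\le\int P=\frac13\int h^3\le\frac M3(36p)^{2/3},$$

so $p^{1/3}\le36^{2/3}M/L$. This would give $q\le p\,h(x_0)\le36^3(M/L)^4$, which is excluded.

By maximality, therefore, $q/2=\int_I|Q_x|=\int_Ih|P_x|$. Cauchy–Schwarz gives (11).

Finally, in the variable $\sqrt h$ the definition of $Q$ reads

$$2(\sqrt h)_{xx}=\big(h^{-1/2}h_x\big)_x=Qh^{-3/2}-\tfrac14h^{5/2}.$$

Integrate over $I$, using $|h^{-1/2}h_x|\le\sqrt{6p}$ and $h^{3/2}\le6\sqrt p$:

$$\frac q2\int_Ih^{-3/2}\le2\sqrt{6p}+\frac32M\sqrt p.$$

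This proves the integral bound in (10). ∎

**Proof of Theorem 2.** Fix a time at which $h$ is admissible. Put $e=-E(h)$ and $\sigma=e/(2M)$. Lemma 7 gives a point at which $q=Q(x_0)$ and $p=P(x_0)$ satisfy

$$q\ge\frac{\sigma^{4/3}}{24},\qquad\frac p{q^3}\le\frac{2304}{\sigma^3},\qquad\frac qp\ge\frac{\sigma}{4\|h\|_\infty^2}. \tag{12}$$

By (2) and (4), $\sigma>5\cdot10^4(M/L)^3$. Since $(5\cdot10^4)^{4/3}>24\cdot36^3$, Lemma 8 applies.

(a) Suppose $h\le N$ at all times. By (10) and (12), the values of $h$ on $I$ lie in a compact subset of $(0,\infty)$ that does not depend on time. So $h^2/f(h)\le Ch$ on $I$, and (11) gives $D\ge cq^2\ge c'e^{8/3}$. Lemma 5 and Proposition 4 then give blow-up, a contradiction.

(b) Here $h^2/f(h)\le c_0^{-1}(h^2+h^{-9/4})$. By (10),

$$\int_I\frac{h^2}{f(h)}\le C\Big(p^{1/3}+\Big(\frac pq\Big)^{3/4}\frac{\sqrt p}q\Big),$$

with $C=C(M,c_0)$. Combining this with (11) and (12),

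$$\frac1D\le C\Big(\frac1q\Big(\frac p{q^3}\Big)^{1/3}+\Big(\frac p{q^3}\Big)^{5/4}\Big)\le C\big(e^{-7/3}+e^{-15/4}\big).$$

Lemma 5 and Proposition 4 prove (b).

(c) Sz.-Nagy's inequality [12] states that, on $\mathbb R$,

$$\int\varphi^4\le\frac9{4\pi^2}\Big(\int|\varphi|\Big)^2\int\varphi_x^2,$$

and the constant is sharp. Equivalently, $E(\varphi)\ge\frac12(1-M^2/M_c^2)\int\varphi_x^2$ for $\varphi\ge0$ of mass $M$.

For $M<M_c$ this bounds $\|h_x\|_2$ on the line. On the circle, cut $h-\min h$ at a zero and extend it by zero to $\mathbb R$. Applying the inequality to this function, and using $\min h\le M/L$, gives

$$\int F(h)\le\frac{1+\eta}2\,\frac{M^2}{M_c^2}\int h_x^2+C_\eta\qquad\text{for every }\eta>0.$$

For small $\eta$ this again bounds $\|h_x\|_2$. So the solution is bounded, and it is global by Proposition 4.

Now let $M>M_c$. Take $M'=M$ on the line and $M'\in(M_c,M)$ on the circle. By sharpness and density there is $0\le\varphi\in C_c^\infty(\mathbb R)$ of mass $M'$ with $E(\varphi)<0$. For large $\lambda$, the datum $h_0=\lambda\varphi(\lambda x)+(M-M')/L$ has mass $M$, and $E(h_0)\le\lambda^3E(\varphi)\to-\infty$. ∎

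## 5. Proof of Proposition 4

The construction follows Bernis and Friedman [2]. We use one standard consequence of parabolic Schauder theory, as in [2, 3]. On a circle, smooth positive data give a smooth positive local solution of (1). It can be continued as long as it stays bounded away from zero and bounded in $C^{1/2,1/8}_{x,t}$.

**A priori estimates.** For an energy solution, $J\in L^2(X\times(0,T'))$ whenever $T'<T$. Test the equation with $1$ on the circle. On the line, test with cutoffs $\chi(x/R)$, whose derivatives have $L^2$ norm $O(R^{-1/2})$. This proves mass conservation.

Suppose $h\le N$ on $X\times[t_1,t_2]$. Then $\int F(h)\le C_NM$ there, and (4) gives

$$\sup_{[t_1,t_2]}\|h_x\|_2^2+\int_{t_1}^{t_2}\big(D+\|J\|_2^2\big)\,dt\le C_N. \tag{13}$$

Let $\eta_\rho$ be a spatial mollifier of width $\rho$. Then $|h-\eta_\rho*h|\le C_N\rho^{1/2}$. By the equation,

$$|\eta_\rho*h(t)-\eta_\rho*h(t')|\le C_N\rho^{-3/2}|t-t'|^{1/2}.$$

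Taking $\rho=|t-t'|^{1/4}$ for small $|t-t'|$ gives, on $X\times[t_1,t_2]$,

$$|h(x,t)-h(x',t')|\le C_N\big(|x-x'|^{1/2}+|t-t'|^{1/8}\big). \tag{14}$$

The constants depend only on $N$ and on upper bounds for $M$, $E(h_0)$, $1/L$ and $\max_{[0,N]}(f+k)$.

In particular, $t\mapsto h(t)$ is continuous in $L^\infty$. Since $|F(s)-F(s')|\le C_N(s+s')|s-s'|$ on $[0,N]$, the function $\int F(h(t))$ is continuous too. Applying (14) with $N+1$ yields $\tau_N>0$, independent of $t_0$, such that

$$\|h(t_0)\|_\infty\le N\ \Longrightarrow\ \|h(t)\|_\infty\le N+1\ \text{ for }t\in[t_0,t_0+\tau_N]\cap[0,T). \tag{15}$$

**Approximation.** Put $X_j=X$ if $X$ is a circle. If $X=\mathbb R$, put $X_j=\mathbb R/2j\mathbb Z$, identified with $[-j,j]$. Choose smooth positive $h_{0,j}$ on $X_j$ such that $h_{0,j}-h_0$ tends to zero in the $H^1\cap L^1$ norm over one period. Define $f_j\le f$ by

$$\frac1{f_j(s)}=\frac1{f(s)}+\frac1{js^4}.$$

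Let $h_j$ be the smooth positive solution with coefficients $f_j$ and $kf_j$. Take $N=\|h_0\|_\infty+1$. For large $j$, estimates (13)–(15) hold uniformly on the part of $[0,\tau_N]$ where $h_j$ exists.

Let $G_j''=1/f_j$ with $G_j(1)=G_j'(1)=0$. Then $G_j(s)\ge(s^{-2}-3)/(6j)$, and

$$\frac d{dt}\int G_j(h_j)=-\int(h_j)_{xx}^2+\int k(h_j)(h_j)_x^2\le C.$$

So $\int h_j^{-2}\le C_j$. By (14), this bounds $\min h_j$ away from zero, because $(\varepsilon+C|x|^{1/2})^{-2}$ has unbounded integral near $x=0$ as $\varepsilon\to0$. Thus $h_j$ exists on all of $[0,\tau_N]$.

**Passage to the limit.** Along a subsequence, $h_j\to h$ locally uniformly, and $\sqrt{f_j(h_j)}\,(P_j)_x$ converges weakly in $L^2$ to some $w$.

On compact subsets of $\{h>0\}$, the derivatives $(h_j)_{xxx}$ are bounded in $L^2$. Hence $h_{xxx}\in L^2_{\rm loc}$ and $w=\sqrt{f(h)}P_x$ on this set. Since $f_j\to f$ uniformly on bounded intervals and $f(0)=0$, the fluxes converge in distributions to $\sqrt{f(h)}\,w=J$.

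On the line, testing with a cutoff gives

$$\int_{2R<|x|<j}h_j(t)\le\int_{R<|x|<j}h_{0,j}+CR^{-1/2}.$$

So on both domains $\int F(h_j(t))\to\int F(h(t))$ for each $t$. Lower semicontinuity now gives (4), and $h$ is an energy solution. Zorn's lemma provides a maximal extension.

**Blow-up at a finite lifespan.** Suppose $T^*<\infty$ and $\liminf_{t\uparrow T^*}\|h(t)\|_\infty<\infty$. By (15), $h$ is bounded on $[0,T^*)$. By (13) and (14), $h(t)$ converges uniformly to some $h(T^*)\in H^1\cap L^1$, and (4) holds at $T^*$.

Start a new energy solution from $h(T^*)$. The concatenation is an energy solution, because the two energy inequalities add. This contradicts maximality. ∎

**Remark (classical solutions).** Suppose $f(s)\le Cs^4$ near $0$. The positivity argument above then works with $f_j=f$, so a smooth positive periodic solution stays smooth and positive as long as it is bounded. Theorems 1 and 2 therefore give finite-time blow-up of *classical positive* solutions when $n\ge4$ and $m>n+2$, and when $4\le n\le17/4$ and $m=n+2$.

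## 6. Limits of the results

**Condition (S) cannot be replaced by $K\to\infty$ in the energy criterion of Theorem 1.** Let $W$ be smooth and convex, with $W=0$ on $[0,1]$ and $W(s)=s-2$ for $s\ge3$. Put

$$F(s)=s^5+\sum_{j\ge1}A_jW(s/10^j),\qquad A_j>0.$$

Then $K(s)\ge20s$. For $H=9\cdot10^j$, let $S(s)=sF(H)/H-F(s)$. The compacton of height $H$ defined by $h_x^2=2S(h)$ is a stationary energy solution. Its width is $2\int_0^H(2S)^{-1/2}ds$ and its energy is $2\int_0^H(S-F)(2S)^{-1/2}ds$. Neither depends on $A_i$ for $i>j$.

As $A_j\to\infty$, the width tends to zero. By dominated convergence,

$$A_j^{-1/2}E\to2\cdot10^j\int_0^9\frac{S_W-W}{\sqrt{2S_W}}\,ds,\qquad S_W(s)=\tfrac79s-W(s).$$

On $(0,9)$ we have $0<S_W\le2$. The integrand is thus at most $1$ on $(0,4)$ and at most $(4-s)/2$ on $(4,9)$, so the limit is negative. Choosing the $A_j$ inductively gives steady states whose masses tend to $0$ and whose energies tend to $-\infty$. We do not decide whether some other solution must blow up for such irregular coefficients.

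**The critical case with $n>17/4$.** For $f=s^n$ in this range, (6), (10) and (11) give only
$$D\ge c\,e^{\,n-1/2}\,\|h\|_\infty^{-(2n-17/2)}.$$
Theorem 2 shows that solutions satisfying (2) are unbounded, but it does not decide whether their lifespan is finite.
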